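\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{thmint}{Theorem}
\renewcommand{\thethmint}{\Alph{thmint}}
\newtheorem{corint}[thmint]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theo]{Example}
\newtheorem*{defint}{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fA}{\mathsf A}\newcommand{\fC}{\mathsf C}
\newcommand{\fG}{\mathsf G}\newcommand{\fH}{\mathsf H}
\newcommand{\fK}{\mathsf K}\newcommand{\fL}{\mathsf L}
\newcommand{\fN}{\mathsf N}\newcommand{\fS}{\mathsf S}
\newcommand{\fT}{\mathsf T}\newcommand{\fU}{\mathsf U}
\newcommand{\SU}{\mathsf{SU}}\newcommand{\Sp}{\mathsf{Sp}}
\newcommand{\mg}{\mathfrak g}\newcommand{\mh}{\mathfrak h}
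\newcommand{\ms}{\mathfrak s}\newcommand{\mt}{\mathfrak t}
\newcommand{\mz}{\mathfrak z}
\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\Hloc}{\mathcal H^{\rm loc}_m}
\newcommand{\e}{\varepsilon}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\diag}{diag}

\title{Almost locally homogeneous spaces and biquotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study closed Riemannian manifolds of bounded curvature and diameter whose local geometry is nearly the same at all points. No lower bound on the volume or on the injectivity radius is assumed. If the fundamental group is finite, such a manifold is almost isometric to a two-sided quotient of a Lie group and diffeomorphic to a compact biquotient, although it need not have the homotopy type of a homogeneous space. For an arbitrary fundamental group, the universal cover is homotopy equivalent to a torus quotient of a compact homogeneous space. This yields a differentiable pinching theorem for every locally homogeneous model of positive Ricci curvature.
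\end{abstract}

\maketitle

\section{Introduction}

Let $\Hloc$ be the moduli space of $m$-dimensional locally homogeneous Riemannian spaces, complete or not. The convergence of sequences inside $\Hloc$ has been studied by Lauret \cite{La}, B\"ohm, Lafuente and Simon \cite{BLS} and Pediconi \cite{Pe1,Pe2}. A feature of the theory in \cite{Pe1,Pe2} is that it compares balls in tangent spaces, so that it remains meaningful under collapse. Here we use the same comparison to ask which \emph{inhomogeneous} manifolds lie near $\Hloc$. This is the stability problem for Singer's theorem \cite{Si}, by which a complete, simply connected, locally homogeneous space is homogeneous.

\begin{defint}
Let $(M,g)$ be complete with $|\sec(g)|\le1$. For $p\in M$, let $\cB_p$ be the unit ball of $T_pM$ with the metric $\exp_p^*g$, pointed at the origin. We call $(M,g)$ \emph{$\e$-locally homogeneous} if the pointed Gromov--Hausdorff distance between $\cB_p$ and $\cB_q$ is at most $\e$ for all $p,q\in M$.
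\end{defint}

When collapse is excluded, almost homogeneity leads to a locally homogeneous metric. Results of this kind are due to Katsuda \cite{Ka} and, for RCD spaces, to Honda and Nepechiy \cite{HN}. With collapse allowed, the classical results concern special models: compact symmetric spaces in the work of Min-Oo and Ruh \cite{MR}, and Euclidean space in the theorem of Gromov and Ruh \cite{Gr,Ru1}. Their conclusion is again a locally homogeneous metric. For general models this conclusion is false. Indeed, Eschenburg \cite{Es} found manifolds whose local geometry approaches that of an Aloff--Wallach space and which are not homotopy equivalent to any compact homogeneous space (see Example \ref{Esch}). They arise by adding a small left component to the right action of the isotropy group. Our main result says that, for finite fundamental group, \emph{every} almost locally homogeneous manifold of bounded diameter arises in this way.

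To state it, we attach some groups to $\mu\in\Hloc$ (see Subsection \ref{groups}). Let $\fH\subset\mathsf O(m)$ be the full isotropy group, $\mh$ its Lie algebra, $\mg=\R^m\oplus\mh$ the Nomizu algebra and $\fG$ the corresponding simply connected Lie group. Then $\fA:=\fG\rtimes\fH$ acts isometrically on $\fG$ for a natural left-invariant metric. We write $X^L$ and $X^R$ for the left- and right-invariant vector fields defined by $X\in\mg$. Finally, we set
$$Y_\mu:=\fK/\fS\,,$$
where $\fS\subset\fG$ is the connected subgroup with Lie algebra $[\mh,\mh]$ and $\fK\supset\fS$ is a maximal compact subgroup of $\fG$. This is a compact, simply connected homogeneous space, even if $\mu$ has no complete representative.

\begin{thmint}\label{A}
For all $m$ and $D,\delta>0$ there is $\e>0$ with the following property. Let $(M^m,g)$ be a closed $\e$-locally homogeneous manifold with $|\sec(g)|\le1$, $\diam(M,g)\le D$ and finite fundamental group. Then there are $\mu\in\Hloc$ and a closed subgroup $\fU\subset\fA$, acting freely on $\fG$, such that:
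\begin{itemize}
\item[i)] there is an $e^\delta$-bi-Lipschitz diffeomorphism from $(M,g)$ to the Riemannian quotient $\fU\backslash\fG$;
\item[ii)] $\Lie(\fU)=\{Z^L+\varphi(Z)^R:Z\in\mh\}$, where $\varphi:\mh\to\mg$ is linear, has norm less than $\delta$ and vanishes on $[\mh,\mh]$;
\item[iii)] $M$ is diffeomorphic to a biquotient $\fT\backslash Y_\mu$, where $\fT$ is a compact group of isometries which acts freely and whose identity component is a torus. If $M$ is simply connected, then $\fT$ is a torus.
\end{itemize}
\end{thmint}

For instance, the collapsing Berger spheres on which the examples of \cite{Pe1} are built have $\mu=S^2\times\R$ and $\fG=\SU(2)\times\R$, with $\varphi$ taking values in the second factor. The diameter bound is necessary, as large spheres show. Without the assumption on the fundamental group claims (i) and (ii) fail too, for the model $\R^3$ and an almost flat Heisenberg manifold. In that generality we obtain a topological statement.

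\begin{thmint}\label{B}
For all $m$ and $D$ there is $\e>0$ with the following property. If $(M^m,g)$ is a closed $\e$-locally homogeneous manifold with $|\sec(g)|\le1$ and $\diam(M,g)\le D$, then its universal cover is homotopy equivalent to $\fT\backslash Y_\mu$, for some $\mu\in\Hloc$ and some torus $\fT$ acting freely and isometrically.
\end{thmint}

In particular $\pi_j(M)\cong\pi_j(Y_\mu)$ for $j\ge3$, and the universal cover is rationally elliptic. In both theorems $\mu$ is the local model of $M$, and it may be prescribed in advance. For $\mu$ with $|\sec(\mu)|\le1$, let $\cB_\mu$ be the unit ball of its geometric model \cite{Pe2}, that is, the unit ball in normal coordinates.

\begin{corint}\label{C}
Let $\mu\in\Hloc$ have $|\sec(\mu)|\le1$ and $\Ric(\mu)>0$, and let $\delta>0$. There is $\e>0$ such that every complete $(M^m,g)$ with $|\sec(g)|\le1$, all of whose balls $\cB_p$ are $\e$-close to $\cB_\mu$, satisfies {\rm(i)--(iii)} of Theorem \ref{A} for this $\mu$. If $\mh$ has trivial centre, then $\fU\backslash\fG$ is locally isometric to $\mu$.
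\end{corint}

\begin{corint}\label{D}
For all $m\ge2$ and $\kappa>0$ there is $\e>0$ such that every closed, simply connected, $\e$-locally homogeneous $m$-manifold with $\kappa\le\sec\le1$ is diffeomorphic to a positively curved homogeneous space, to an Eschenburg space of dimension $6$ or $7$, or to a Bazaikin space.
\end{corint}

The proofs start from a reduction of the frame bundle which almost satisfies the Maurer--Cartan equation of $\fG$. Such objects are the \emph{almost Lie groups} of Ruh \cite{Ru2}, see also \cite{MR,Gh,GMR}. The main step is to show that their universal covers never collapse.

\begin{thmint}\label{E}
Let $\fG$ be any simply connected Lie group, with Maurer--Cartan form $\omega$, maximal compact subgroup $\fK$ and an inner product on its Lie algebra $\mg$. Let $P_n$ be closed manifolds with coframes $\omega_n:TP_n\to\mg$ such that
\begin{equation}\label{MC}
\Omega_n:=d\omega_n+\tfrac12[\omega_n,\omega_n]\to0\quad\text{uniformly, with all derivatives along the frame fields.}
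\end{equation}
Assume that the metrics $|\omega_n|^2$ have uniformly bounded diameter. Then, along a subsequence, the universal covers $(\wt P_n,\omega_n)$ converge to $(\fG,\omega)$ in the pointed $\cC^\infty$-topology. For each $g\in\fG$ and $n$ large, the embeddings realizing the convergence restrict to homotopy equivalences $g\fK\to\wt P_n$.
\end{thmint}

The reason is that $\pi_2(\fG)=0$. The role of the second homotopy group in collapse is known from the work of Petrunin and Tuschmann \cite{PT} and of Fang and Rong \cite{FR}. Our other tools are the fibration theorem of \cite{Fu,CFG} and the averaging method of Grove, Karcher and Ruh \cite{GK,GKR}. We argue by compactness, so the constants $\e$ are not effective.

Section \ref{prel} fixes notation and recalls these tools. The almost Lie groups are constructed in Section \ref{local}, and Theorem \ref{E} is proved in Section \ref{almost}. Section \ref{main} contains the remaining proofs, and Appendix \ref{app} a lemma on compact group actions. Manifolds are connected unless stated otherwise. We pass to subsequences freely, and ``bounded'' means bounded independently of $n$.

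\section{Preliminaries}\label{prel}

\subsection{The groups of a locally homogeneous space}\label{groups}

For an orthonormal frame $u$ of a Riemannian $m$-manifold, put $\rho(u):=(u^*\nabla^k\Rm)_{k\ge0}$, and let $\rho^s(u)$ be its truncation at $k=s$. Let $\theta$ be the solder form and $\varpi$ the Levi-Civita connection form on the frame bundle.

Fix a frame $u_0$ of a representative of $\mu$, and let $\fH\subset\mathsf O(m)$ be the stabilizer of $\rho(u_0)$. The frames with $\rho(u)=\rho(u_0)$ form a principal $\fH$-bundle $P_\mu$. Locally homogeneous spaces are real analytic, so any two of these frames are related by a local isometry. Hence the coframe
\begin{equation}\label{omega}
\theta\oplus\varpi_{\mh}:TP_\mu\to\mg:=\R^m\oplus\mh\,,
\end{equation}
where $\varpi_\mh$ is the orthogonal projection of $\varpi$ to $\mh$, has constant structure functions. They make $\mg$ a Lie algebra, the Nomizu algebra, for which \eqref{omega} satisfies the Maurer--Cartan equation. The group $\fH$ acts faithfully on $\mg$ by automorphisms, with derivative $\operatorname{ad}|_\mh$, and it preserves the standard inner product of $\R^m\oplus\mh\subset\R^m\oplus\mathfrak{so}(m)$.

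We give $\fG$ the metric $|\omega|^2$. The group $\fA=\fG\rtimes\fH$ consists precisely of the diffeomorphisms $a$ of $\fG$ with
\begin{equation}\label{defA}
a^*\omega=h\cdot\omega\quad\text{for some }h\in\fH\,.
\end{equation}
Its Lie algebra is the direct sum of ideals $\mg^R\oplus\mh^L$. Write $\mh=\ms\oplus\mz$, where $\ms=[\mh,\mh]$ and $\mz$ is the centre. We choose a maximal compact subgroup $\fA_c=\fK\rtimes\fH$ of $\fA$ containing $\fH$. The right translations by $\fS$ form a compact normal subgroup $\fS'\subset\fA$ with Lie algebra $\ms^L$. Thus $\fS'\subset\fA_c$, and $\fA_c/\fS'$ acts isometrically and transitively on $Y_\mu=\fK/\fS$.

\begin{lemma}\label{ss}
If Lie algebra homomorphisms $\iota_n:\ms\to\Lie(\fA)$ converge to $Z\mapsto Z^L$, then $\iota_n(\ms)=\ms^L$ for $n$ large.
\end{lemma}

\begin{proof}
The $\mg^R$-component $\beta_n$ is a homomorphism and $\ms=[\ms,\ms]$, so $\|\beta_n\|\le C\|\beta_n\|^2$. As $\beta_n\to0$, it eventually vanishes. Then $\iota_n(\ms)$ lies in $[\mh,\mh]^L$ and has the same dimension.
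\end{proof}

\begin{lemma}\label{cpt}
Let $\fU\subset\fA$ be a closed subgroup with finitely many components, acting freely and cocompactly on $\fG$. After conjugating $\fU$, the group $\fU_c:=\fU\cap\fA_c$ is maximal compact in $\fU$, and $\fU_c\backslash\fK\to\fU\backslash\fG$ is a diffeomorphism.
\end{lemma}

\begin{proof}
Conjugate a maximal compact subgroup of $\fU$ into $\fA_c$. The inclusions $\fU_c\subset\fU$ and $\fA_c\subset\fA$ are homotopy equivalences. Hence so is the embedding of closed, possibly disconnected, manifolds $\fU_c\backslash\fA_c\to\fU\backslash\fA$. It is onto, because the mod $2$ fundamental class of a component is not carried by a proper closed subset. So it is a diffeomorphism. Now divide by $\fH$ on the right.
\end{proof}

\subsection{Two tools from convergence theory}

\begin{theo}[\cite{Fu}, {\cite[Sec 2--4]{CFG}}]\label{fib}
Let $P_n$ be closed Riemannian manifolds of a fixed dimension with $|\nabla^k\Rm|$ bounded for each $k\ge0$. Let $\chi_n:P_n\to B$ be $o(1)$-Gromov--Hausdorff approximations to a closed Riemannian manifold. For $n$ large there are fibre bundles $f_n:P_n\to B$ with the following properties.
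\begin{itemize}
\item[a)] $d(f_n,\chi_n)\to0$, the map $f_n$ is an $o(1)$-almost Riemannian submersion, and each covariant derivative of $df_n$ is bounded. The fibres are connected and their intrinsic diameters tend to $0$.
\item[b)] Each fibre is a quotient $\Delta\backslash\fN$, where $\fN$ is a simply connected nilpotent Lie group and $\Delta\subset\fN\rtimes\operatorname{Aut}(\fN)$. The subgroup $\Delta\cap\fN$ is a lattice of $\fN$, of index at most $w=w(\dim P_n)$ in $\Delta$. The induced metric on $\fN$ is $o(1)$-close, in each $\cC^k$-norm, to a left-invariant one.
\end{itemize}
\end{theo}

By (a), horizontal lifts of radial geodesics give, over a ball $B_r(b)\subset B$ of fixed small radius, uniformly bi-Lipschitz trivializations
\begin{equation}\label{triv}
f_n^{-1}(B_r(b))\cong f_n^{-1}(b)\times B_r(b)\,.
\end{equation}

The second tool is a form of the stability of compact group actions. It is proved in Appendix \ref{app}.

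\begin{lemma}\label{equiv}
Let complete manifolds $(X_n,x_n)$ converge to $(X,x)$ in the pointed $\cC^\infty$-topology, through embeddings $\phi_n$. Let $\fC_n$ be compact groups of isometries of $X_n$ with $\diam(\fC_nx_n)$ bounded. Along a subsequence, there are a compact group $\fC$ of isometries of $X$, each of which is a limit of elements of $\fC_n$, and homomorphisms $\lambda_n:\fC_n\to\fC$ with the following property. On any precompact $\fC$-invariant open set there are, for $n$ large, embeddings $\psi_n$ into $X_n$ such that
$$\psi_n\circ\lambda_n(c)=c\circ\psi_n\quad\text{for all }c\in\fC_n\,,\qquad\phi_n^{-1}\psi_n\to\operatorname{Id}\ \text{ in }\cC^\infty.$$
\end{lemma}

\section{Local convergence and the adapted frame bundle}\label{local}

Let $(M_n,g_n)$ be complete $m$-manifolds with $|\sec(g_n)|\le1$. We say that they \emph{converge locally} to $\mu\in\Hloc$ if, for some $r>0$, the central $r$-balls of $\cB_p$ converge in the pointed Gromov--Hausdorff sense to an $r$-ball of $\mu$, uniformly in $p\in M_n$.

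\subsection{Existence of the model and smoothing}

\begin{lemma}\label{model}
If $M_n$ is $\e_n$-locally homogeneous with $\e_n\to0$, then a subsequence converges locally to some $\mu\in\Hloc$.
\end{lemma}

\begin{proof}
Since $1<\pi/2$, any two points of $\cB_p$ are joined by a unique geodesic in $\cB_p$. Hence, for $|x|<\frac14$, the $\frac14$-ball about $x$ in $\cB_p$ is isometric to the central $\frac14$-ball of $\cB_{\exp_p(x)}$. By the local Cheeger--Gromov theorem, a sequence $\cB_{p_n}$ subconverges to a $\cC^{1,\alpha}$-Riemannian manifold. As $\e_n\to0$, every other choice of base points has the same limit. Therefore the central $\frac14$-ball of the limit is locally homogeneous. A locally homogeneous $\cC^0$-Riemannian manifold is isometric to a smooth one \cite{LN}.
\end{proof}

\begin{prop}\label{smooth}
If $(M_n,g_n)$ converges locally to $\mu$, there are metrics $\bar g_n$ with $e^{-o(1)}g_n\le\bar g_n\le e^{o(1)}g_n$ and with $|\nabla^k\Rm(\bar g_n)|$ bounded for each $k\ge0$.
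\end{prop}

\begin{proof}
By \cite{Shi}, there are Ricci flows $g_n(t)$ on a fixed interval $[0,t_0]$, starting at $g_n$, with
$$|\nabla^k\Rm(g_n(t))|\le C_kt^{-k/2}\,,\qquad e^{-Ct}g_n\le g_n(t)\le e^{Ct}g_n\,.$$
Take any $p_n\in M_n$ and pull the flows back to $\cB_{p_n}$. On a central ball of fixed radius, a subsequence converges smoothly for $t>0$, up to diffeomorphisms, to a Ricci flow of bounded curvature. As $t\to0$, its distance functions tend to that of $\mu$.

We apply the regularity theorem of Deruelle, Schulze and Simon \cite[Thm 1.6]{DSS}. It concerns possibly incomplete Ricci flows with $|\Rm|\le c/t$ and $\Ric$ bounded below, in which the balls of a fixed radius about a given point stay precompact. If the limit distance at $t=0$ is, near that point, the distance of a smooth Riemannian metric, then the flow extends smoothly to $t=0$ near that point. So our limit flow is smooth up to $t=0$, with initial metric $\mu$. The local Shi estimates with bounds on the initial derivatives \cite[Thm 3.29]{MT} now bound $|\nabla^k\Rm|$ at the centre, on a fixed time interval $[0,t_1]$, by a constant $C_k'$ independent of the points $p_n$. It follows that
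$$\limsup_{n\to\infty}\ \sup_{M_n}|\nabla^k\Rm(g_n(t))|\le C_k'\quad\text{for all }k\text{ and all }t\in(0,t_1]\,.$$
Set $\bar g_n:=g_n(t_n)$, with $t_n\to0$ slowly enough.
\end{proof}

From now on we replace $g_n$ by $\bar g_n$. In normal coordinates at arbitrary frames, the metrics then subconverge smoothly on a small ball, and every limit is locally isometric to $\mu$.

\subsection{The adapted frame bundle}

\begin{prop}\label{red}
For $n$ large there are an open subgroup $\fH'\subset\fH$, connected principal $\fH'$-bundles $P_n\to M_n$ and $\fH'$-equivariant coframes $\omega_n:TP_n\to\mg$ satisfying \eqref{MC}. The fundamental vector field of $Z\in\mh$ is $\omega_n^{-1}(Z)$, and $(P_n,|\omega_n|^2)\to M_n$ is a Riemannian submersion. If $\diam M_n$ is bounded, so is $\diam P_n$.
\end{prop}

\begin{proof}
A descending chain of compact Lie groups stabilizes, so $\fH$ is the stabilizer of $\rho^s(u_0)$ for some $s$. On the frame bundle of $M_n$, the equivariant map $\rho^s$ takes values in an arbitrarily small neighbourhood of the orbit $\mathsf O(m)\cdot\rho^s(u_0)$. Compose it with the nearest point projection to the orbit. The preimage of $\rho^s(u_0)$ is a principal $\fH$-subbundle. Let $P_n$ be one of its components, whose structure group $\fH'$ we may assume independent of $n$, and put $\omega_n:=\theta\oplus\varpi_\mh$.

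This construction is local, it is continuous under smooth convergence of metrics, and on $\mu$ it gives \eqref{omega}. Hence $\Omega_n$ and its derivatives tend to zero along every sequence of frames, which is \eqref{MC}. For the last claim, note that $P_n/\fH^0\to M_n$ is a connected covering of bounded degree and that the $\fH^0$-orbits have a fixed diameter.
\end{proof}

\section{Collapsing sequences of almost Lie groups}\label{almost}

In this section $(P_n,\omega_n)$ is as in Theorem \ref{E}, with base points $p_n\in P_n$ and lifts $\tilde p_n\in\wt P_n$. By \eqref{MC}, each covariant derivative of the curvature of $P_n$, and of $\omega_n$, is bounded.

\subsection{The limit space}

Paths are piecewise smooth and defined on $[0,1]$. The \emph{control} of a path $c$ is $\xi:=\omega_n(\dot c)$, or $\omega(\dot c)$ if $c$ lies in $\fG$. A control and an initial point determine a path, its \emph{development}.

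\begin{lemma}\label{dev}
The following statements hold in $P_n$ and in $\wt P_n$.
\begin{itemize}
\item[i)] If $\|\xi\|_{L^1},\|\xi'\|_{L^1}\le L$, the developments of $\xi$ from $x$ and of $\xi'$ from $x'$ end at distance at most $C_L\big(d(x,x')+\|\xi-\xi'\|_{L^1}\big)$.
\item[ii)] Let $c,c'$ be paths in $\fG$ from $e$ to the same point. Let $c_n,c_n'$ be paths from the base point whose controls converge in $L^1$ to those of $c,c'$. Then $c_n$ and $c_n'$ are joined by a homotopy $H_n$ of paths from the base point whose end points trace a curve of length $o(1)$.
\end{itemize}
\end{lemma}

\begin{proof}
For a family of paths $c_s(t)$ with controls $\xi_s$, the function $\eta:=\omega_n(\partial_sc)$ satisfies
\begin{equation}\label{var}
\partial_t\eta=\partial_s\xi-[\xi,\eta]+\Omega_n(\partial_tc,\partial_sc)\,.
\end{equation}
For (i), interpolate linearly between the controls, move the initial point along a minimal geodesic, and use Gronwall's inequality.

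For (ii), choose a piecewise smooth homotopy $H$ from $c$ to $c'$ with fixed ends, and develop the controls of its paths from the base point. In $\fG$, equation \eqref{var} holds without its last term, and $\eta$ vanishes at $t=1$. Hence $\eta|_{t=1}=o(1)$ for the developed family. To obtain $H_n$, join the two ends of this family to $c_n$ and $c_n'$ by linear interpolation of controls.
\end{proof}

\begin{prop}\label{limit}
A subsequence of $(P_n)$ converges in the Gromov--Hausdorff sense to the Riemannian quotient $B=\Lambda\backslash\fG$ by a closed subgroup $\Lambda$. Let $f:\fG\to B$ be the projection. If the controls of paths $c_n$ from $p_n$ converge in $L^1$ to that of a path $c$ from $e$, then $c_n$ converges uniformly to $f\circ c$.
\end{prop}

\begin{proof}
Let $B$ be a Gromov--Hausdorff limit. By Lemma \ref{dev}(i) and a diagonal argument, we may assume that for each control the end points of its developments from $p_n$ converge in $B$. By Lemma \ref{dev}(ii), the limit depends only on the end point of the development from $e$ in $\fG$. This defines a $1$-Lipschitz map $f:\fG\to B$ for which the last claim holds. By Lemma \ref{dev}(i), $f(g_1)=f(g_2)$ implies $f(g_1g)=f(g_2g)$ for all $g$. So the nonempty fibres of $f$ are the cosets $\Lambda g$ of a closed subgroup.

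Given $g\in\fG$ and $y\in B$, consider minimal geodesics of $P_n$ whose ends converge to $f(g)$ and $y$. By the geodesic equation and \eqref{MC}, their controls subconverge uniformly to a smooth control. Its development from $g$ has length $d(f(g),y)$ and ends in $f^{-1}(y)$. Thus $f$ is onto and induces an isometry $\Lambda\backslash\fG\to B$.
\end{proof}

\subsection{The fibres}\label{fibres}

Theorem \ref{fib} now gives bundles $f_n:P_n\to B$. Put $b:=f(e)$ and $F_n:=f_n^{-1}(b)=\Delta_n\backslash\fN_n$. Moving $p_n$ by $o(1)$, we may assume that it is the image of the unit of $\fN_n$.

Using exponential coordinates for orthonormal bases, we identify each $\fN_n$ with $\R^a$, where $a=\dim\Lambda$. The scalar curvature of a nilpotent Lie group is $-\frac14$ times the sum of the squares of its structure constants, so these constants are bounded. Hence we may assume that the group laws and the metrics converge smoothly on compact sets to those of a nilpotent Lie group $\fN=\R^a$ with a left-invariant metric.

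The pull-backs of $\omega_n$ to $\fN_n$ subconverge smoothly to a solution of the Maurer--Cartan equation. This solution is $\nu^*\omega$ for an isometric immersion $\nu:\fN\to\fG$ with $\nu(0)=e$. Since $f_n(F_n)=b$, Proposition \ref{limit} gives $f\circ\nu\equiv b$. Thus
$$\nu:\fN\to\Lambda^0$$
is a local isometry defined on a complete manifold, and so it is the universal covering. In particular, $\Lambda^0$ is aspherical.

As $\pi_1(\fG)=\pi_2(\fG)=0$, the boundary map $\pi_2(B)\to\pi_1(\Lambda^0)$ is an isomorphism. Lifting loops to $\fN$ gives a bijection
$$z:\pi_2(B)\to\nu^{-1}(e)\subset\R^a.$$
We compare it with the boundary maps $\partial_n:\pi_2(B)\to\pi_1(F_n)=\Delta_n$.

\begin{prop}\label{flux}
The image $A_n$ of $\partial_n$ lies in the centre of $\fN_n$. The group $\pi_2(B)$ is free abelian of finite rank, the maps $z$ and $\partial_n$ extend to linear maps $\pi_2(B)\otimes\R\to\R^a$, the extension of $z$ is injective, and $\partial_n\to z$.
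\end{prop}

\begin{proof}
In any fibration, the image of $\pi_2$ of the base is central in $\pi_1$ of the fibre. Let $(x,\alpha)\in\fN_n\rtimes\operatorname{Aut}(\fN_n)$ be central in $\Delta_n$. Then $\operatorname{Ad}(x)\circ\alpha$ fixes a lattice pointwise, so it is the identity. Thus $\alpha$ is unipotent and of finite order. Hence $\alpha$ is trivial and $x$ is central. In particular, $\partial_n$ is additive as a map to $\R^a$.

Fix $\sigma\in\pi_2(B)$ and a path $c$ in $\R^a$ from $0$ to $z(\sigma)$. Choose a homotopy $H$ in $\fG$ from the constant loop to the loop $\nu\circ c$. Then $f\circ H$ represents $\sigma$. The controls of the projections $c_n$ of $c$ to $F_n$ converge to that of $\nu\circ c$. Lemma \ref{dev}(ii) turns $H$ into a homotopy $H_n$ from the constant path to $c_n$. Its end points trace a curve of length $o(1)$ between two points of $F_n$. By \eqref{triv}, a homotopy of size $o(1)$ with fixed ends moves this curve to a curve $k_n$ in $F_n$ of length $o(1)$.

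We have obtained a disc in $P_n$ whose boundary is $c_n$ followed by the reverse of $k_n$. By Proposition \ref{limit}, its projection to $B$ is uniformly close to a reparametrization of $f\circ H$, so it represents $\sigma$ for $n$ large. Therefore $\partial_n\sigma$ moves $0\in\fN_n$ to a point at distance $o(1)$ from $z(\sigma)$. This means that $\partial_n\sigma\to z(\sigma)$.

It follows that $z$ is additive. Being injective with discrete image, it identifies $\pi_2(B)$ with a discrete subgroup of $\R^a$. The remaining claims follow.
\end{proof}

Let $\widehat F_n$ be the component through $\tilde p_n$ of the preimage of $F_n$ in $\wt P_n$. The homotopy sequence gives $\widehat F_n=A_n\backslash\fN_n$. We write $[y]$ for the point of $\widehat F_n$ defined by $y\in\R^a$. Since $\pi_2(F_n)=0$, Proposition \ref{flux} shows that for $n$ large
\begin{equation}\label{cons}
\pi_2(P_n)=0\,,\qquad |x|\ge c>0\ \text{ for all }x\in A_n\setminus\{0\}\,,\qquad\diam(\R A_n/A_n)\le C\,.
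\end{equation}

\begin{lemma}\label{proper}
Let $c_n$ be paths in $\wt P_n$ from $\tilde p_n$ to $x_n\in\widehat F_n$, whose controls converge in $L^1$ to that of a path $c$ in $\fG$ from $e$ to $g$. Then $g=\nu(y)$ for some $y\in\R^a$, and the intrinsic distance in $\widehat F_n$ from $x_n$ to $[y]$ tends to $0$. In particular, points of $\widehat F_n$ at bounded distance from $\tilde p_n$ in $\wt P_n$ are at bounded intrinsic distance from it.
\end{lemma}

\begin{proof}
The projections of $c_n$ to $B$ are contractible loops converging to $f\circ c$. Hence $f\circ c$ is a contractible loop, which means that $g\in\Lambda^0$. Write $g=\nu(y)$. A path in $\R^a$ from $0$ to $y$ projects to paths in $\widehat F_n$ whose controls converge to that of another path from $e$ to $g$. By Lemma \ref{dev}(ii), $d(x_n,[y])\to0$ in $\wt P_n$. By \eqref{triv}, the same holds in $\widehat F_n$. For the last claim, apply this to minimal geodesics, whose controls subconverge.
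\end{proof}

\subsection{Proof of Theorem \ref{E}}

By \eqref{cons}, a ball of fixed radius in $\fN_n$ embeds in $\widehat F_n$. By \eqref{triv}, the unit ball about $\tilde p_n$ in $\wt P_n$ then has volume bounded below. So the injectivity radius at $\tilde p_n$ is bounded below \cite{CGT}. The deck group acts with quotient of bounded diameter, so the injectivity radius is bounded below on all of $\wt P_n$.

A subsequence of $(\wt P_n,\omega_n,\tilde p_n)$ therefore converges smoothly to a complete pointed manifold $X$ with a coframe satisfying the Maurer--Cartan equation. Development gives a covering $\fG\to X$. Suppose that $g$ is sent to the base point, and develop in $\wt P_n$ a path from $e$ to $g$. The developments end at distance $o(1)$ from $\tilde p_n$. Close them up by short segments and apply Lemma \ref{proper}. We get $g=\nu(y)$, where $y$ is a limit of points of $A_n$. By Proposition \ref{flux}, $y\in z(\pi_2(B))$, so $g=e$. Hence $X=\fG$.

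Let $\phi_n$ be the embeddings realizing the convergence. The compositions $g\fK\to\wt P_n\to P_n\to B$ converge uniformly to $f|_{g\fK}$, so they are eventually homotopic to it. Since $\Lambda^0$ and $F_n$ are aspherical, $f|_{g\fK}$ and $f_n$ induce isomorphisms on $\pi_j$ for $j\ge3$. Hence so does $\phi_n|_{g\fK}$. Both $g\fK$ and $\wt P_n$ are $2$-connected, the latter by \eqref{cons}. Whitehead's theorem completes the proof. \qed

\section{Proof of the main results}\label{main}

By Lemma \ref{model} and an argument by contradiction, it suffices to consider closed manifolds $M_n$ of bounded diameter which converge locally to some $\mu$, and to prove the conclusions, for this $\mu$, along a subsequence. We apply Section \ref{almost} to the bundles of Proposition \ref{red}.

Let $\fU_n$ be the group of all lifts to $\wt P_n$ of the elements of $\fH'$. It contains the deck group $\Gamma_n$ of $P_n$. It acts freely, properly and isometrically, and
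\begin{equation}\label{Un}
M_n=\fU_n\backslash\wt P_n\,,\qquad\wt M_n=\fU_n^0\backslash\wt P_n\,,\qquad\pi_0(\fU_n)=\pi_1(M_n)\,.
\end{equation}
Each element of $\fU_n$ transforms $\omega_n$ by an element of $\fH$. By \eqref{defA}, any limit of such elements belongs to $\fA$.

\subsection{Orbits of the centre}

The groups $\fU_n$ may be noncompact, and their circle subgroups may be very long. So we need some control before Lemma \ref{equiv} can be used.

For $Z\in\mz$, let $\gamma_n(Z)\in\fU_n$ be the time-one flow of $\omega_n^{-1}(Z)$. It commutes with $\Gamma_n$, and it belongs to $\Gamma_n$ exactly when $Z$ lies in the lattice $\mz_\Z:=\{Z\in\mz:\exp_\fH Z=1\}$. The function
$$\ell_n(Z):=d(\tilde p_n,\gamma_n(Z)\tilde p_n)$$
is subadditive and satisfies $\ell_n(Z)\le|Z|$. Let $\mt_n\subset\mz$ be the span of $\ker\gamma_n\subset\mz_\Z$.

\begin{prop}\label{drift}
There are linear maps $\tau_n$ from $\mz$ to Euclidean spaces, with $\ker\tau_n=\mt_n$, such that for $Z_n\in\mz$ the sequence $\ell_n(Z_n)$ is bounded if and only if $|\tau_nZ_n|$ is bounded. If the groups $\pi_1(M_n)$ are finite, then $\gamma_n(\mz)\backslash\wt P_n$ has bounded diameter.
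\end{prop}

\begin{proof}
Let $q_n:\widehat F_n\to\overline\fN_n:=\fN_n/\R A_n$ be the projection, and identify $\overline\fN_n$ with its Euclidean Lie algebra. By \eqref{cons} and Lemma \ref{proper}, points $x_n\in\widehat F_n$ stay at bounded distance from $\tilde p_n$ if and only if $|q_n(x_n)|$ is bounded.

For $n$ large, the composition $\mz_\Z\to\Gamma_n\to\pi_1(B)$ does not depend on $n$, as one sees by applying Proposition \ref{limit} to generators. Let $S$ be $w!$ times its kernel, with $w$ as in Theorem \ref{fib}. Choose $S'\subset\mz_\Z$ so that $S\oplus S'$ has finite index in $\mz_\Z$. Then $S'$ injects into $\pi_1(B)$, while $\gamma_n(S)\subset(\Delta_n\cap\fN_n)/A_n$. Define
$$\tau_n(s+s'):=\big(q_n(\gamma_n(s)\tilde p_n),\,s'\big)\in\overline\fN_n\oplus\R S'\,,\qquad s\in S,\ s'\in S'.$$
The logarithm is additive on commuting elements of $\overline\fN_n$, so $\tau_n$ extends linearly to $\mz$. It is bounded on generators, hence its norm is bounded. It is thus enough to prove the equivalence for $Z_n=s_n+s_n'\in S\oplus S'$.

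If $\ell_n(Z_n)$ is bounded, then the images of $Z_n$ in $\pi_1(B)$ are represented by loops of bounded length, so $s_n'$ is bounded. If $|\tau_nZ_n|$ is bounded, then $s'_n$ is bounded by definition. This reduces the equivalence to the case $s_n'=0$, which was settled in the first paragraph.

Since $w!\ker\gamma_n\subset S\cap\ker\tau_n$, we have $\mt_n\subset\ker\tau_n$. Conversely, $\ker\tau_n$ has a bounded orbit and $\mz/\ker\gamma_n$ acts properly. So the image of $\ker\tau_n$ in $\mz/\mt_n$ is a bounded subspace, and hence zero.

Now let $\pi_1(M_n)$ be finite. The sequence $\pi_1(\fH^0)\to\Gamma_n\to\pi_1(M_n)$ is exact and $\mz_\Z\to\pi_1(\fH^0)$ has finite cokernel. Hence $\gamma_n(S\oplus S')$ has finite index in $\Gamma_n$. Therefore $S'$ has finite index in the fixed group $\pi_1(B)$, and every point of $\wt P_n$ is at bounded distance from $\gamma_n(S')\widehat F_n$. Also, $\gamma_n(S)$ has finite index in $\Delta_n/A_n$. So the connected abelian subgroup $\tau_n(\R S)$ is cocompact in $\overline\fN_n$, and thus equal to it. As $\|\tau_n\|$ is bounded, every point of $\overline\fN_n$ is at bounded distance from $\tau_n(S)$. By \eqref{cons}, every point of $\widehat F_n$ is at bounded distance from $\gamma_n(S)\tilde p_n$.
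\end{proof}

\begin{lemma}\label{lattice}
If the groups $\pi_1(M_n)$ are finite, there are discrete normal subgroups $\fL_n\subset\fU_n$ such that the manifolds $Q_n:=\fL_n\backslash\wt P_n$ have bounded diameter and injectivity radius bounded below.
\end{lemma}

\begin{proof}
Identify the image of $\tau_n$ isometrically with $\R^k$, where we may take $k$ independent of $n$. Conjugation by $\fU_n$ on $\gamma_n(\mz)$ is given by the orthogonal action on $\mz$ of the finite group $\Phi:=\pi_0(\fH')$. This action preserves $\mz_\Z$ and $\mt_n$. So it induces a representation $\sigma_n$ on $\R^k$ which preserves the lattice $\tau_n(\mz_\Z)$.

Let $D'$ be a bound for $\diam P_n$. The displacement function of $\gamma_n(Z)$ is $\Gamma_n$-invariant, so it oscillates by at most $2D'$. Hence $|\ell_n(hZ)-\ell_n(Z)|\le2D'$ for $h\in\Phi$. By Proposition \ref{drift}, the representations $\sigma_n$ are bounded, and we may assume that $\sigma_n\to\sigma$. The maps
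$$T_n:=\frac1{|\Phi|}\sum_{h\in\Phi}\sigma_n(h)\sigma(h)^{-1}$$
tend to the identity and satisfy $\sigma_n(h)T_n=T_n\sigma(h)$. In particular, $\sigma$ preserves some lattice $\Sigma\subset\R^k$. Put
$$\fL_n:=\{\gamma_n(Z):Z\in\mt_n^\perp,\ \tau_nZ\in T_n\Sigma\}\,.$$
This subgroup is normal in $\fU_n$. Replace $\Sigma$ by a large fixed multiple. Proposition \ref{drift} then gives $\ell_n\ge2D'+1$ on the nontrivial elements of $\fL_n$, so they move every point by at least $1$. Together with the bound for $\wt P_n$ from the proof of Theorem \ref{E}, this bounds the injectivity radius of $Q_n$ from below.

The lattices $T_n\Sigma$ have bounded covering radius. By Proposition \ref{drift}, every point of $\gamma_n(\mz)\tilde p_n$, and hence every point of $\wt P_n$, is at bounded distance from $\fL_n\tilde p_n$.
\end{proof}

\subsection{The two structure theorems}

\begin{proof}[Proof of Theorem \ref{A}]
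By Lemma \ref{lattice}, a subsequence of $(Q_n)$ converges smoothly to a closed manifold $Q$. The groups $\fU_n/\fL_n$ act freely, properly and isometrically on $Q_n$, so they are compact. Lemma \ref{equiv} gives diffeomorphisms $\psi_n:Q\to Q_n$, along which the metrics converge smoothly, and which conjugate $\fU_n/\fL_n$ into the limit group $\fC$.

Lift them to $\tilde\psi_n:\wt Q\to\wt P_n$. The coframes $\tilde\psi_n^*\omega_n$ subconverge to a complete Maurer--Cartan coframe, which identifies $\wt Q$ isometrically with $\fG$. Since $Q$ is compact, $\tilde\psi_n$ is $e^{o(1)}$-bi-Lipschitz on all of $\fG$. Every lift to $\wt Q$ of an element of $\fC$ is a limit of elements of $\fU_n$, so it lies in $\fA$. Therefore
$$\fU:=\tilde\psi_n^{-1}\,\fU_n\,\tilde\psi_n\subset\fA\,.$$
This group acts freely and properly, so it is closed. Claim (i) follows from \eqref{Un} and Proposition \ref{smooth}.

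The Lie algebra of $\fU$ consists of the fields $(\tilde\psi_n^*\omega_n)^{-1}(Z)$, $Z\in\mh$, and these converge to $Z^L$. So it is the graph of a small linear map $\mh^L\to\mg^R$. By Lemma \ref{ss} it contains $\ms^L$. This is claim (ii).

By \eqref{Un}, $\fU$ has finitely many components. Lemma \ref{cpt} shows that $M_n$ is diffeomorphic to $\fU_c\backslash\fK$. The compact normal subgroup $\fS'$ is contained in $\fU_c$, and $\fT:=\fU_c/\fS'$ has abelian Lie algebra. It acts freely on $Y_\mu$, with quotient $\fU_c\backslash\fK$, and $\pi_0(\fT)=\pi_1(M_n)$. This proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Let $\fC_n\subset\fU_n^0$ be the connected subgroup with Lie algebra $\ms\oplus\mt_n$. It is compact and normal, and $\fU_n^0/\fC_n\cong\mz/\mt_n$ is a vector group. So $\wt M_n$ is homotopy equivalent to $\fC_n\backslash\wt P_n$. The orbits of the semisimple factor of $\fC_n$ are quotients of a fixed compact Lie group. Together with Proposition \ref{drift}, this shows that $\diam(\fC_n\tilde p_n)$ is bounded.

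Apply Lemma \ref{equiv} to the convergence $\wt P_n\to\fG$. The limit group $\fC$ is a compact subgroup of $\fA$, so $\fC\subset g\fA_cg^{-1}$ for some $g\in\fG$. It preserves $g\fK$. We obtain equivariant embeddings $\psi_n$ of a neighbourhood of $g\fK$, and by Theorem \ref{E} the maps $\psi_n:g\fK\to\wt P_n$ are homotopy equivalences. Both actions of $\fC_n$ are free, so
$$\lambda_n(\fC_n)\backslash g\fK\longrightarrow\fC_n\backslash\wt P_n$$
is a homotopy equivalence. Since $\psi_n^*\omega_n\to\omega$, Lemma \ref{ss} shows that the semisimple factor of $\lambda_n(\fC_n)$ is $\fS'$. Hence the space on the left is $\fT\backslash Y_\mu$ for the torus $\fT:=g^{-1}\lambda_n(\fC_n)g/\fS'$.
\end{proof}

\subsection{Applications}

\begin{proof}[Proof of Corollary \ref{C}]
Let complete manifolds $M_n$ converge locally to $\mu$. For $n$ large, the metrics of Proposition \ref{smooth} have Ricci curvature bounded below by a positive constant. By Myers' theorem, the $M_n$ are closed, with bounded diameter and finite fundamental group. So the proof of Theorem \ref{A} applies. If $\mz=0$, then $\fU^0=\fS'$. In this case $\fU\backslash\fG$ is covered by $\fG/\fS$, which is locally isometric to $\mu$.
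\end{proof}

\begin{proof}[Proof of Corollary \ref{D}]
Take a sequence as in the statement with $\e_n\to0$. The diameters are bounded, so along a subsequence $M_n\cong\fT\backslash Y_\mu$ for a torus $\fT$. Lower curvature bounds pass to limits of the convex balls $\cB_p$, so $\sec(\mu)\ge\kappa$.

By the proof of \cite[Prop A.1]{Pe1}, $\mu$ is an algebraic limit of globally homogeneous spaces of $\fG$ whose isotropy algebras have derived algebra $\ms$. So there is a simply connected, positively curved one, say $X$. It is compact. Hence $\fG=\fK\times\R^k$ with $\fK$ semisimple, and $X=\fK/\fH_1$ for a connected subgroup $\fH_1$ with $[\fH_1,\fH_1]=\fS$. The group $\fH^0$ acts on $\fK$ by inner automorphisms preserving $\fS$. So $\fT$ acts on $Y_\mu=\fK/\fS$ through $\fK\times N_\fK(\fS)^0$, and $\dim\fT=\dim\fH_1/\fS$.

If $\fH_1=\fS$, then $M_n\cong X$. Otherwise, the classification of positively curved homogeneous spaces \cite{WZ} leaves the following cases.
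\begin{itemize}
\item[a)] $X$ is a complex projective space, with $\fK=\SU(l+1)$ or $\Sp(l+1)$. Then $Y_\mu$ is a sphere and $\fT$ is a circle acting linearly and freely. So $M_n\cong X$.
\item[b)] $X$ is $\SU(3)/\fT^2$ or an Aloff--Wallach space, with $\fK=\SU(3)$ or $\SU(3)\times\SU(2)$. Then $Y_\mu=\SU(3)$ and $\fT$ acts by left and right translations. So $M_n$ is an Eschenburg space.
\item[c)] $X$ is the Berger space $B^{13}$. Then $Y_\mu=\SU(5)/\Sp(2)$ and $\fT$ is a circle acting through $\SU(5)\times\mathsf U(1)$. So $M_n$ is a Bazaikin space. \qedhere
\end{itemize}
\end{proof}

We close with an instance of Eschenburg's construction, which shows that biquotients cannot be replaced by homogeneous spaces in Theorem \ref{A}, Theorem \ref{B} or Corollary \ref{C}.

\begin{example}\label{Esch}
For even $n\ge2$, let the circle act on $\SU(3)$ by
$$\zeta\cdot g:=\diag(\zeta,\bar\zeta,1)\,g\,\diag(\zeta^n,\zeta^n,\zeta^{-2n})^{-1}.$$
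If $\zeta$ has a fixed point, the two diagonal matrices are conjugate. The second has a repeated eigenvalue, so $\zeta=\pm1$, and $\zeta=-1$ is excluded because $n$ is even. Thus the action is free. Let $E_n$ be the quotient of a fixed bi-invariant metric.

The generator of the action, divided by $n$, converges smoothly to a nonzero left-invariant field. So the local quotient metrics converge smoothly, and uniformly in the base point, to the normal homogeneous metric of the Aloff--Wallach space $W_{1,1}$, which has positive Ricci curvature. After a fixed rescaling, $E_n$ has $|\sec|\le1$ and bounded diameter, and it is $o(1)$-locally homogeneous. On the other hand, $H^4(E_n;\Z)$ has order $3n^2-1\equiv2\pmod3$. By Eschenburg's criterion \cite{Es}, see also \cite{Sha}, $E_n$ is not homotopy equivalent to any compact Riemannian homogeneous space.
\end{example}

\appendix

\section{Stability of compact group actions}\label{app}

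\begin{proof}[Proof of Lemma \ref{equiv}]
Since the orbits $\fC_nx_n$ are bounded, every sequence $\phi_n^{-1}c_n\phi_n$ with $c_n\in\fC_n$ subconverges in $\cC^\infty_{\rm loc}$ to an isometry of $X$. Passing to a subsequence, the sets $\phi_n^{-1}\fC_n\phi_n$ converge to a compact group $\fC$ of isometries.

Fix a frame $u$ at $x$. The orbit $\fC u\cong\fC$ is a compact submanifold of the linear frame bundle of $X$. Projecting $d(\phi_n^{-1}c\phi_n)u$ to this orbit defines continuous maps $\lambda_n':\fC_n\to\fC$. The distance between $\lambda_n'(cc')$ and $\lambda_n'(c)\lambda_n'(c')$ tends to $0$ uniformly. By \cite{GKR}, a continuous map from any compact Lie group to $\fC$ whose multiplicative defect is small enough, in terms of $\fC$ alone, differs from a homomorphism by at most a fixed multiple of that defect. This gives homomorphisms $\lambda_n$ with $d(\lambda_n,\lambda_n')\to0$.

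An isometry is determined by its value on one frame. Hence the maps $\phi_n^{-1}c^{-1}\phi_n\lambda_n(c)$ converge to the identity in $\cC^\infty_{\rm loc}$, uniformly in $c\in\fC_n$. Define $\psi_n(y)$ as the Riemannian centre of mass \cite{GK} of the map
$$\fC_n\to X_n\,,\qquad c\mapsto c^{-1}\phi_n(\lambda_n(c)y)$$
with respect to the Haar probability measure. The invariance of this measure gives the equivariance of $\psi_n$. The implicit function theorem, applied to the equation of the centre of mass for the smoothly converging metrics, gives $\phi_n^{-1}\psi_n\to\operatorname{Id}$ in $\cC^\infty_{\rm loc}$. In particular, $\psi_n$ is an embedding on any given precompact set for $n$ large.
\end{proof}

\begin{thebibliography}{GMR}
\small

\bibitem[BLS]{BLS} C. B\"ohm, R. Lafuente, M. Simon, \emph{Optimal curvature estimates for homogeneous Ricci flows}, Int. Math. Res. Not. (2019).

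\bibitem[CFG]{CFG} J. Cheeger, K. Fukaya, M. Gromov, \emph{Nilpotent structures and invariant metrics on collapsed manifolds}, J. Amer. Math. Soc. 5 (1992).

\bibitem[CGT]{CGT} J. Cheeger, M. Gromov, M. Taylor, \emph{Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds}, J. Differential Geom. 17 (1982).

\bibitem[DSS]{DSS} A. Deruelle, F. Schulze, M. Simon, \emph{On the regularity of Ricci flows coming out of metric spaces}, J. Eur. Math. Soc. 24 (2022); arXiv:1904.11870.

\bibitem[Es]{Es} J.-H. Eschenburg, \emph{New examples of manifolds with strictly positive curvature}, Invent. Math. 66 (1982).

\bibitem[FR]{FR} F. Fang, X. Rong, \emph{Positive pinching, volume and second Betti number}, Geom. Funct. Anal. 9 (1999).

\bibitem[Fu]{Fu} K. Fukaya, \emph{Collapsing Riemannian manifolds to ones with lower dimension II}, J. Math. Soc. Japan 41 (1989).

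\bibitem[Gh]{Gh} P. Ghanaat, \emph{Almost Lie groups of type $\R^n$}, J. Reine Angew. Math. 401 (1989).

\bibitem[GMR]{GMR} P. Ghanaat, M. Min-Oo, E. A. Ruh, \emph{Local structure of Riemannian manifolds}, Indiana Univ. Math. J. 39 (1990).

\bibitem[Gr]{Gr} M. Gromov, \emph{Almost flat manifolds}, J. Differential Geom. 13 (1978).

\bibitem[GK]{GK} K. Grove, H. Karcher, \emph{How to conjugate $C^1$-close group actions}, Math. Z. 132 (1973).

\bibitem[GKR]{GKR} K. Grove, H. Karcher, E. A. Ruh, \emph{Jacobi fields and Finsler metrics on compact Lie groups with an application to differentiable pinching problems}, Math. Ann. 211 (1974).

\bibitem[HN]{HN} S. Honda, A. Nepechiy, \emph{Locally homogeneous RCD spaces}, arXiv:2404.02390.

\bibitem[Ka]{Ka} A. Katsuda, \emph{A pinching problem for locally homogeneous spaces}, J. Math. Soc. Japan 41 (1989).

\bibitem[La]{La} J. Lauret, \emph{Convergence of homogeneous manifolds}, J. London Math. Soc. 86 (2012).

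\bibitem[LN]{LN} N. Lebedeva, A. Nepechiy, \emph{Locally homogeneous $C^0$-Riemannian manifolds}, arXiv:2007.11917.

\bibitem[MR]{MR} M. Min-Oo, E. A. Ruh, \emph{Comparison theorems for compact symmetric spaces}, Ann. Sci. \'Ecole Norm. Sup. 12 (1979).

\bibitem[MT]{MT} J. Morgan, G. Tian, \emph{Ricci flow and the Poincar\'e conjecture}, Clay Math. Monographs 3, 2007.

\bibitem[Pe1]{Pe1} F. Pediconi, \emph{Convergence of locally homogeneous spaces}, arXiv preprint, November 2019.

\bibitem[Pe2]{Pe2} F. Pediconi, \emph{A compactness theorem for locally homogeneous spaces}, arXiv:1911.05062.

\bibitem[PT]{PT} A. Petrunin, W. Tuschmann, \emph{Diffeomorphism finiteness, positive pinching, and second homotopy}, Geom. Funct. Anal. 9 (1999).

\bibitem[Ru1]{Ru1} E. A. Ruh, \emph{Almost flat manifolds}, J. Differential Geom. 17 (1982).

\bibitem[Ru2]{Ru2} E. A. Ruh, \emph{Almost Lie groups}, Proc. Int. Congress of Mathematicians, Berkeley, 1986.

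\bibitem[Sha]{Sha} K. Shankar, \emph{Strong inhomogeneity of Eschenburg spaces}, Michigan Math. J. 50 (2002).

\bibitem[Shi]{Shi} W.-X. Shi, \emph{Deforming the metric on complete Riemannian manifolds}, J. Differential Geom. 30 (1989).

\bibitem[Si]{Si} I. M. Singer, \emph{Infinitesimally homogeneous spaces}, Comm. Pure Appl. Math. 13 (1960).

\bibitem[WZ]{WZ} B. Wilking, W. Ziller, \emph{Revisiting homogeneous spaces with positive curvature}, J. Reine Angew. Math. 738 (2018).

\end{thebibliography}

\end{document}
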